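\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\ori}{\mathfrak o}
\newcommand{\V}{\mathsf V}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\vd}{\mathrm{vd}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

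\title[Shifted potentials and stable homotopy invariants]{Shifted potentials and stable homotopy invariants for semistable sheaves on Calabi--Yau four-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli stack of semistable sheaves on a family of Calabi--Yau four-folds has a single smooth Darboux chart, invariant under the unitary group, in which the square of the Kuranishi section is the period of the second Chern character. This gives Donaldson--Thomas invariants for every Chern character, with no orientability assumption, as stable maps out of the suspended Milnor fibre of the period. If they are non-zero in degree $j$, the class stays algebraic on a locus of codimension at most $j$, however singular its Hodge locus is. For the fibres of a Lagrangian fibration the stable map is non-zero, although the reduced virtual cycle vanishes.

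\medskip
\noindent{\bf MSC codes:} 14N35, 14J35, 14D23, 14C30, 55P91

\noindent{\bf Keywords:} Calabi--Yau four-folds, semistable sheaves, shifted potentials, vanishing cycles, Hodge loci, equivariant stable homotopy.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A moduli space of sheaves on a Calabi--Yau four-fold is locally the zero locus of an isotropic section of an orthogonal bundle. The imaginary part of the section has the same zeros, and Borisov and Joyce \cite{BJ}, following Donaldson and Thomas \cite{DT}, use this to count sheaves. Borisov, Katzarkov, Sheshmani and Yau \cite{BKSY} halve the equations globally and equivariantly on the stable locus of a Quot-scheme. Their aim is to encode the moduli stack by one bundle, one section and one co-section, the $-1$-shifted potential.

For counting sheaves, two things are missing from this picture. The stable locus is usually not compact. Also, once the four-fold is deformed the section is no longer isotropic, since the Chern character need not remain a Hodge class. We deal with both.

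Let $\{X_b\}_{b\in B}$ be a germ of a projective family of Calabi--Yau four-folds with volume forms $\Omega_b$, and let $v$ be a Chern character on $X_0$. Put
\begin{equation}\label{period}
W(b):=-8\pi^2\int_{X_b}v_2\wedge\Omega_b,\qquad \vd:=2-\chi(v,v).
\end{equation}
Let $\phi$ be the complex of integral vanishing cycles of $W$, and $\V$ the suspension of its Milnor fibre at $0$. Write the stack of Gieseker semistable sheaves of class $v$ as $\pi\colon\M=[Z/\mathrm{PGL}_n]\to B$, where $Z\subseteq Y\times B$ is the semistable part of a Quot-scheme in its Pl\"ucker embedding. Let $K=\mathrm{PU}(n)$, and let $P_0\subseteq Z_0$ be the compact set on which the moment map vanishes.

\begin{theo}
For every such family and every $v$ the following hold.
\begin{enumerate}
\item On a $K$-invariant neighbourhood of $Z$ there are a smooth complex $K$-bundle $E$, an invariant non-degenerate quadratic form $Q$ on $E$, and an invariant section $s$ generating the ideal of $Z$, such that
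\[Q(s)=W.\]
\item The section $\Im s$ defines a class $\Lambda\in H^{-\vd}(\M,\pi^!\phi\otimes\ori)$, where $\ori$ is the orientation system, and hence homomorphisms
\[[\M_0]_j\colon \widetilde H_j(\V;\Z)\longrightarrow H^{\rm BM}_{\vd+j}(\M_0;\ori).\]
It also defines a $K$-equivariant stable map $\beta\colon\V\to P_0^{-\tau}$, where $\tau$ is a virtual bundle of rank $\vd+\dim K$. These invariants do not depend on the choices made in constructing $(E,Q,s)$.
\item If $[\M_0]_j\neq0$, or if $\beta$ is non-zero on the stable homotopy group $\pi_j^s(\V)$, then the set of $b$ for which $X_b$ carries a semistable sheaf of class $v$ has codimension at most $j$ at $0$.
\item For the ideal sheaves of the fibres of a Lagrangian fibration $X_0\to\PP^2$, the trace-free version of $\beta$ is non-zero, while all $[\M_0]_j$ vanish on this component.
\end{enumerate}
\end{theo}

\subsection*{Background}
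For derived schemes, global smooth models were constructed in \cite{BSY}, \cite{Pr} and \cite{OT2}. Karpov \cite{Ka} treats analytic families under a local exactness assumption. That the failure of isotropy in a family is measured by the superpotential $W$ of \cite{GVW} was expected by Thomas and proved, \'etale locally and in the algebraic setting, by Park \cite{Pa}. In the introduction to \cite{Pa} it is predicted that an analytic version of Joyce's conjecture on Lagrangian classes would attach to the moduli stack a map from the vanishing cohomology of $W$ to Borel--Moore homology. The class $\Lambda$ gives a map of this kind unconditionally. For an algebraic approach to Joyce's conjecture see \cite{KKPS}. Keeping a stable map rather than a homology class is the idea of Bauer and Furuta \cite{BF}.

Our construction does not use the derived Darboux theorem. Nor does it use the finite type dg Quot-scheme of Ciocan-Fontanine and Kapranov, in which a flaw is reported in a footnote of \cite{BKSY}. The geometric input is the Chern--Weil identity behind \cite{DT}, applied over Artin rings. The conditions we then impose are convex, so local solutions can be glued and averaged.

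\subsection*{Applications}
Bae, Kool and Park \cite{BKP} define reduced virtual cycles, also on stacks of semistable sheaves, and show that their non-vanishing implies the variational Hodge conjecture for $v_2$. Their cycle has real dimension $\vd+\rho$, where $\rho$ is the rank of the Hessian of $W$ on the Kuranishi space. Part (3) gives a criterion in every degree $j$. In particular it applies to singular and non-reduced Hodge loci, whose codimension exceeds $\rho$. Part (4) shows that the stable map sees more than the reduced cycle even when the Hodge locus is smooth. We also exhibit a simple sheaf on a Calabi--Yau orbifold which has positive virtual dimension and yet is isolated.

We do not prove the variational Hodge conjecture for any new four-fold: in (4) the algebraicity of the class is already known. We do not prove the functoriality in Joyce's conjecture, and we do not compare our classes with those of \cite{BJ}, \cite{BKP} on singular moduli spaces. As in \cite{BKSY}, the presentation by a Quot-scheme is fixed throughout.

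\subsection*{Contents of the paper}
Section \ref{one} relates obstructions to the period. Section \ref{two} constructs the global chart. In Section \ref{three} we define the invariants and prove the criterion for algebraicity. Section \ref{four} contains the examples.

\section{Quot-schemes, obstructions and the period}\label{one}

Let $S$ be a smooth affine variety. Let $\mathcal X\subseteq\PP^M\times S$ be a smooth projective family of connected four-folds, with a nowhere vanishing relative $4$-form $\Omega$. Let $B\subseteq S(\C)$ be a ball around a point $0$. We identify the rational cohomology of the fibres over $B$, and fix the Chern character $v$ of a non-zero sheaf on $X_0$. The function \eqref{period} is holomorphic and $W(0)=0$. For a sheaf $F$ on $X_b$, the \emph{Serre form} on $\Ext^2(F,F)$ is
\[\langle e,e'\rangle:=\int_{X_b}\Omega_b\wedge\tr(e\circ e').\]

We recall the construction of the moduli space (\cite{Si} \S1, \cite{HL} \S4.3). For $m\gg0$, consider pairs consisting of a semistable sheaf $F$ on a fibre, with the Hilbert polynomial of $v$, and an isomorphism $\C^n\cong H^0(F(m))$. They form an open subscheme of a relative Quot-scheme. For $l\gg m$ the quotients
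\begin{equation}\label{plucker}
\C^n\otimes H^0(\PP^M,\cO(l-m))\longrightarrow H^0(F(l))
\end{equation}
embed it as a closed subscheme of $Y\times S$, where $Y$ is the semistable locus in the Pl\"ucker space $\PP(U)$. Let $Z\subseteq Y\times B$ be the open and closed part of this subscheme, restricted to $B$, on which the Chern character is $v$. Let $I$ be its ideal. We write
\[G:=\mathrm{PGL}_n(\C),\quad K:=\mathrm{PU}(n),\quad \M:=[Z/G],\quad N:=\dim_\C Y,\quad T:=T_Y|_Z.\]

Let $\mu\colon\PP(U)\to\mathfrak k^*$ be the moment map. Its zero set is a compact subset of $Y$. So $P:=Z\cap\{\mu=0\}$ is proper over $B$, and $P_b/K$ is the coarse moduli space on $X_b$ \cite{Ki}.

\begin{proposition}\label{complex}
There is a complex of $G$-equivariant holomorphic bundles on $Z$
\[C=\big[\mathfrak{gl}_n\otimes\cO_Z\to T\to C^2\to C^3\to C^4\big],\]
placed in degrees $0,\dots,4$, and an equivariant surjection $\varepsilon\colon(C^2)^*\to I/I^2$, such that:
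\begin{enumerate}
\item[(i)] $C$ represents the relative $R\!\Hom$ of the universal sheaf with itself;
\item[(ii)] $\varepsilon$ vanishes on the image of $(C^3)^*$, and its composition with the differential $I/I^2\to T^*$ is the transpose $d^t$ of $d\colon T\to C^2$;
\item[(iii)] for $z\in Z$, with sheaf $F$ and maximal ideal $\m\subseteq\cO_{Y\times B,z}$, the element
\[\ob_z\in\ker(d\colon C^2_z\to C^3_z)\otimes I/\m I\]
given by $\varepsilon$ represents, in $\Ext^2(F,F)\otimes I/\m I$, the obstruction to extending the universal sheaf from $\cO/I$ to $\cO/\m I$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work algebraically over $S$ and then restrict. The derived stack of sheaves on the fibres has relative tangent complex $R\!\Hom(F,F)[1]$ \cite{TV}, and it induces the usual obstruction theory \cite{STV}. Let $\mathbf Z$ be the $\mathrm{GL}_n$-torsor of bases of $H^0(F(m))$ over its semistable part. The quotients \eqref{plucker} define an equivariant morphism $\mathbf Z\to Y\times S$, whose truncation is our closed embedding.

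Let $\mathbb L$ be the cotangent complex of this morphism, restricted to the truncation. It is perfect, of amplitude $[-3,-1]$, and $\mathcal H^{-1}(\mathbb L)$ surjects onto $I/I^2$. Scalars act trivially and there is a linearized ample bundle. So $\mathbb L$ has a resolution $(C^4)^*\to(C^3)^*\to(C^2)^*$ by $G$-equivariant bundles, and this defines $\varepsilon$.

The cotangent complex of the moduli stack is the cone of $\mathbb L[-1]\to[T^*\to\mathfrak{gl}_n^*]$. The source lies in degrees $\leq0$ and the target in degrees $\geq0$. So this morphism is determined by its effect on $\mathcal H^0$, which is the differential. This proves (i) and (ii). Finally, $\varepsilon$ represents the class of the square-zero extension $\cO/I^2\to\cO/I$, which gives (iii).
\end{proof}

The next statement is a pointwise analytic form of Theorem D of \cite{Pa}.

\begin{proposition}\label{square}
Let $z\in Z$, let $f_1,\dots,f_k$ be minimal generators of $I$ at $z$, and write $\ob_z=\sum c_i\otimes f_i$. Then in $\cO_{Y\times B,z}$
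\[W\equiv\sum_{i,j}\langle[c_i],[c_j]\rangle f_if_j\pmod{\m I^2}.\]
\end{proposition}

\begin{proof}
By Krull's theorem it is enough to prove the congruence in $R:=\cO_{Y\times B,z}/\m^e$ for all large $e$. Let $J$ be the image of $I$ in $R$. By the Artin--Rees lemma, $J/\m J=I/\m I$ for large $e$.

Let $X$ be the fibre on which the sheaf of $z$ lives. Choose a smooth trivialization of $\mathcal X$ near $X$ in which the slices $\{x\}\times B$ are holomorphic (\cite{Vo} Prop.~9.5). Then local holomorphic coordinates $\zeta_a$ on the fibres, and the form $\Omega$, depend holomorphically on the base. Taking Taylor expansions, we regard them as functions and forms on $X$ with values in $R$. Let $\mathcal F^1\subseteq A^*(X)\otimes R$ be the ideal generated locally by the $d\zeta_a$. The quotient by $\mathcal F^1$ is the Dolbeault algebra of the family over $R$; as an algebra it is $A^{0,*}(X)\otimes R$. The form $\Omega_R$ is closed, and $\Omega_R\wedge\mathcal F^1=0$.

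The universal sheaf over $R/J$ has a finite locally free resolution. Its underlying smooth bundles are $V^\bullet\otimes R/J$, for a graded bundle $V^\bullet$ on $X$ with Chern character $v$. Lift the differential to a smooth map $\delta$ over $R$. Lift the $\bar\partial$-operators, and extend them to connections $\nabla$ on $V^\bullet\otimes R$. Let $\Theta$ be the class modulo $\mathcal F^1$ of
\[(\delta+\nabla)^2=\delta^2+[\nabla,\delta]+F_\nabla .\]
It vanishes modulo $J$, so $\Theta=\sum\gamma_if_i$ with $\gamma_i\in A^{0,*}(\End V^\bullet)\otimes R$ of total degree $2$. By the Bianchi identity the reductions of the $\gamma_i$ modulo $\m$ are cocycles. This is the Dolbeault description of the obstruction: one lifts the differential and squares it (see \cite{IM}). So these cocycles represent the classes $[c_i]$, up to a common sign.

The terms $\delta^2$ and $[\nabla,\delta]$ raise the degree in $V^\bullet$, so they do not contribute to supertraces. The form $\str F_\nabla^2$ represents $-8\pi^2v_2\otimes1$, because $\nabla$ differs from a connection with constant coefficients by an $R$-valued $1$-form. Therefore, in $R$,
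\[W=\int_X\Omega_R\wedge\str F_\nabla^2=\int_X\Omega_R\wedge\str\Theta^2=\sum_{i,j}f_if_j\int_X\Omega_R\wedge\str(\gamma_i\gamma_j).\]
The last integral is $\langle[c_i],[c_j]\rangle$ modulo $\m$.
\end{proof}

\section{Global potentials on the semistable locus}\label{two}

A function on $Z$ will be called \emph{smooth} if it is locally the restriction of a smooth function on $Y\times B$. The same applies to sections of bundles.

\subsection{An invariant orthogonal bundle}
A \emph{duality} is a smooth symmetric map $\theta\colon(C^2)^*\to C^2$ with the following property at every point of $Z$: if $d^t\eta=0$, then $\theta\eta$ is a cocycle, and
\[\langle[\theta\eta],[c]\rangle=\eta(c)\quad\text{for all cocycles } c.\]
Dualities exist locally. Indeed, relative Serre duality is locally represented by a chain map $C^*[-4]\to C$, and we take the middle component of its symmetrization. The defining condition is convex and $K$-invariant. So a partition of unity and averaging give a $K$-invariant duality $\theta$ on all of $Z$.

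The following formula is a case of Ranicki's algebraic surgery \cite{Ra}; compare \cite{OT1} Prop.~4.1. Consider the symmetric map
\[\lambda\colon(C^2)^*\oplus T\longrightarrow C^2\oplus T^*,\qquad\lambda(\eta,t):=(\theta\eta+dt,\;d^t\eta).\]
Let $E$ be its image. As for any symmetric map, the formula $q(\lambda x,\lambda x'):=x(\lambda x')$ defines a non-degenerate symmetric form on each fibre of $E$.

\begin{proposition}\label{bundle}
$E$ is a smooth $K$-bundle on $Z$, of rank $r:=\chi(v,v)+2N-2n^2$. At each point, the space of cocycles in $C^2_z$ lies in $E_z$ and is the orthogonal complement of $d(T_z)$. On this space $q$ is the pull-back of the Serre form.
\end{proposition}

\begin{proof}
The projection $E_z\to T_z^*$ has image $\operatorname{im}d^t$. Its kernel consists of the vectors $\theta\eta+dt$ with $d^t\eta=0$. These are all the cocycles, because $\theta$ is a duality and the Serre form is non-degenerate. Put $h^i:=\dim H^i(C_z)$. The map $d\colon T_z\to C_z^2$ has rank $N-h^1-n^2+h^0$. Hence
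\[\dim E_z=h^2+2(N-h^1-n^2+h^0)=r.\]
So $\lambda$ has constant rank, and $E$ and $q$ are smooth.

We have $q((dt,0),(c,\xi))=\xi(t)$, which identifies the complement of $d(T_z)$. If $c=\theta\eta+dt$ with $d^t\eta=0$, and $c'$ is a cocycle, then $q(c,c')=\eta(c')=\langle[c],[c']\rangle$.
\end{proof}

After a twist, $C^2$ is generated by a finite-dimensional representation of $G$. So $E$ is the image of a smooth invariant orthogonal projector in a $K$-bundle defined on all of $Y\times B$. Extend the projector to an invariant self-adjoint endomorphism, and take the spectral subspace for the eigenvalues near $1$. This extends $E$ to an invariant neighbourhood of $Z$. We extend $q$ too, shrinking the neighbourhood whenever necessary.

A \emph{real form} of an orthogonal bundle $E$ is a real subbundle $E_\R$, on which the form is positive definite, with $E=E_\R\oplus iE_\R$. Invariant real forms exist and form a contractible space, since $\mathrm O(r,\C)/\mathrm O(r)$ is a symmetric space of non-compact type. We fix one for $q$, and use the resulting Hermitian norm.

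\subsection{An invariant section and its square}
A smooth section $s$ of $E$ is \emph{adapted} if near every point of $Z$ it can be written as $s=\sum s_if_i$, with $f_i\in I$ and $s_i$ smooth, in such a way that
\begin{equation}\label{adapted}
\sum s_i(z)\otimes f_i=\ob_z\quad\text{in }E_z\otimes I/\m_zI
\end{equation}
for all $z\in Z$ in that neighbourhood. Condition \eqref{adapted} is preserved if the $f_i$ are expressed holomorphically through other generators of $I$.

\begin{proposition}\label{chart}
There is an invariant adapted section $s$ near $Z$. Its components generate $I\cdot C^\infty$, and its derivative along $Y$ at $z\in Z$ is $d\colon T_z\to E_z$. Moreover, there is a smooth invariant quadratic form $\alpha$ on $E$, with $\|\alpha\|<1$, such that $Q:=q+\alpha$ satisfies $Q(s)=W$.
\end{proposition}

\begin{proof}
Choose a smooth map $j\colon C^2\to E$ that is the identity on cocycles, for instance the orthogonal projection inside $C^2\oplus T^*$. Let $\{e_i\}$ be a local holomorphic frame of $C^2$, and let $f_i\in I$ lift $\varepsilon(e_i^*)$. If $s_i$ is a smooth extension of $j(e_i)$, then $\sum s_if_i$ is adapted. A partition of unity gives a global adapted section.

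Its average over $K$ is again adapted. Indeed, $\ob$ is equivariant. Locally on $G\times Y\times B$, the translates of the $f_i$ are holomorphic combinations of fixed generators of $I$. So, using a partition of unity on $K$, we can integrate the coefficients.

Fix $z\in Z$, and write $s=\sum s_if_i$ with $f_i$ minimal generators of $I$ at $z$. Since $\varepsilon$ is surjective, \eqref{adapted} shows that the vectors $s_i(z)$ are linearly independent. So near $z$ we have $f_i=\ell_i(s)$ for some smooth linear forms $\ell_i$ on $E$, and $s$ generates $I\cdot C^\infty$. The formula for the derivative follows from Proposition \ref{complex}(ii).

By Propositions \ref{square} and \ref{bundle} we can write $W=\sum w_{ij}f_if_j$, with $w_{ij}$ holomorphic and $w_{ij}(z)=q(s_i(z),s_j(z))$. The quadratic form
\[\alpha_z:=\sum_{i,j}\big(w_{ij}-q(s_i,s_j)\big)\ell_i\ell_j\]
satisfies $\alpha_z(s)=W-q(s)$ and vanishes at $z$. In particular $\|\alpha_z\|<1$ near $z$. The conditions $\alpha(s)=W-q(s)$ and $\|\alpha\|<1$ are convex and $K$-invariant, so we can glue and average once more.
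\end{proof}

The form $Q$ is non-degenerate, since $\|\alpha\|<1$. This proves part (1) of the Theorem. By a \emph{chart} we will mean a triple $(E,Q,s)$ obtained in this way, together with an invariant real form $E_\R$ for $Q$. Writing $s=x+iy$ we have
\begin{equation}\label{real}
|x|^2-|y|^2=\Re W,\qquad 2\,x\cdot y=\Im W.
\end{equation}
Hence
\begin{equation}\label{zeros}
\{y=0\}\subseteq\{W\in\R_{\geq0}\},\qquad\{y=0\}\cap\{W=0\}=Z.
\end{equation}

\begin{remark}
Suppose that $B$ is a point, so that $W=0$. The Koszul complex of $y$ is a perfectly obstructed derived $C^\infty$-manifold with a $K$-action, whose set of points is $Z$. By \eqref{real}, the co-section $x$ is a cocycle of degree $-1$ in this complex, that is, an invariant $-1$-shifted potential. Together $x$ and $y$ cut out $Z$ with its non-reduced structure. These are the data sought in \cite{BKSY}, now on the whole semistable locus, with invariance under the compact group $K$.
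\end{remark}

\begin{proposition}\label{unique}
Any two charts are joined, near $Z$, by a smooth family of charts parametrized by $[0,1]$.
\end{proposition}

\begin{proof}
Any two resolutions of $\mathbb L$ are dominated by a third. So consider a quasi-isomorphism $\psi\colon C\to C'$ that is the identity in degrees $0,1$ and is compatible with $\varepsilon$. If $\theta$ is a duality for $C$, then $\psi\theta\psi^t$ is one for $C'$, and $\lambda'=(\psi\oplus1)\lambda(\psi\oplus1)^t$. Since $E$ and $E'$ have the same rank, $\psi\oplus1$ is an isometry $E\to E'$. It preserves $\ob$.

We may therefore assume that both charts use the same complex. Interpolate linearly between the dualities, and repeat the construction over $Y\times B\times[0,1]$. The extensions of $E$ and $q$ off $Z$ can be prescribed at the two ends. The same is true of $s$, $\alpha$ and the real forms, because they range over convex or contractible sets.
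\end{proof}

\begin{remark}\label{tracefree}
Suppose that $v_0>0$ and $v_1=0$. Gluing and averaging as above, we lift $a\mapsto a\cdot\mathrm{id}_F$ to a smooth invariant map from $H^2(X_b,\cO)$ to the cocycles in $C^2$. By Serre duality its image is a non-degenerate subbundle of $E$. The trace of $\ob_z$ is the obstruction to extending $\det F$, and this vanishes because $v_1=0$. So $\ob_z$ takes values in the orthogonal complement of this subbundle, and we can use the complement in place of $E$. This is the \emph{trace-free version}. Everything below holds for it, with $\vd$ increased by $h^{0,2}$.
\end{remark}

\section{Invariants and Hodge loci}\label{three}

Let $D\subseteq B$ be a small open ball around $0$, and put $D_-:=D\cap\{\Re W<0\}$. Then $D_-$ has the homotopy type of the Milnor fibre, and $\V$ is the cofibre of $(D_-)_+\to D_+$. If $W$ is Morse--Bott of rank $\rho\geq0$, then $\V\simeq S^\rho$. We use the vanishing cycles in the form
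\[\phi:=\big(R\Gamma_{\{\Re W\geq0\}}\Z_B\big)\big|_{W^{-1}(0)},\qquad H^j(\phi_0)=H^j(D,D_-;\Z).\]

\subsection{The class $\Lambda$ and the stable map $\beta$}
Fix a chart. Let $\ori$ be the orientation system of $E_\R$, and let $p\colon Y\times B\to B$ be the projection. Pull back the equivariant Thom class of $E_\R$ by $y$. By \eqref{zeros} the result is supported in $\{\Re W\geq0\}$, and its support meets $\{W=0\}$ in $Z$. Restricting to $\{W=0\}$ we obtain
\[\Lambda\in H^r_{K,Z}(p^*\phi\otimes\ori)\cong H^{-\vd}(\M,\pi^!\phi\otimes\ori).\]
Here we used that $p^!=p^*[2N]$, that $K\to G$ is a homotopy equivalence, and that $r-2N+2\dim_\C G=-\vd$. Since $\phi[\dim B]$ is Verdier self-dual, $\Lambda$ gives a map from $H^*(\phi)$ to the Borel--Moore homology of $\M$, of the form predicted in \cite{Pa}.

The restriction of $\Lambda$ to $Y\times\{0\}$ lies in $H^r_{K,Z_0}(Y;\phi_0\otimes\ori)$. The slant product with it is
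\[[\M_0]_j\colon H_j(D,D_-;\Z)\longrightarrow H^{r-j}_{K,Z_0}(Y;\ori)=H^{\rm BM}_{\vd+j}(\M_0;\ori).\]

To obtain compactness we add the moment map to the equations. Put
\[\Phi:=(y,\mu)\in\Gamma(E_\R\oplus\mathfrak k^*),\qquad\tau:=TY-E_\R-\mathfrak k^*.\]
The real rank of $\tau$ is $\vd+\dim K$. The compact semi-algebraic $K$-set $P_0$ is a finite $K$-CW complex \cite{PS}, hence an equivariant neighbourhood retract. Let $L\subseteq Y$ be a small compact invariant neighbourhood of $P_0$, with smooth boundary and with an equivariant retraction $L\to P_0$. By \eqref{zeros}, the zero set of $\Phi$ on $L\times\{0\}$ is $P_0$. So, after shrinking $D$, the section $\Phi$ has no zeros on $\partial L\times D$. It has none on $L\times D_-$ either.

By equivariant Atiyah duality (\cite{LMS} Ch.~III), the Thom spectrum $L^{-\tau}$ is the spectrum of sections of the fibrewise sphere of $E_\R\oplus\mathfrak k^*$ over $L$ that are trivial on $\partial L$. Let $\EE$ be the spectrum of $K$-fixed points of $P_0^{-\tau}$. For every open $D'\subseteq D$ such that $\Phi$ has no zeros on $L\times D'$, the section $\Phi$ and the retraction thus define a class
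\[[\Phi]\in\EE^0(D,D'),\]
compatible with shrinking $D'$. Taking $D'=D_-$ gives the equivariant stable map
\[\beta\colon\V\longrightarrow P_0^{-\tau}.\]
If all the sheaves are stable, then $K$ acts freely on $L$ and we can divide by it. In that case $\beta$ is an ordinary stable map to the Thom spectrum of a virtual bundle of rank $-\vd$ on the moduli space.

\begin{proposition}\label{invariance}
The invariants $\Lambda$ and $\beta$ do not depend on the chart, and they are compatible with base change. For $b\in W^{-1}(0)$ close to $0$, let $\V_b$ and $\beta_b$ be the corresponding objects at $b$. Then the two compositions
\[\V_b\xrightarrow{\ \beta_b\ }P_b^{-\tau}\longrightarrow P_0^{-\tau},\qquad\V_b\longrightarrow\V\xrightarrow{\ \beta\ }P_0^{-\tau}\]
are equal. The unlabelled maps come from $P_b\subseteq L\to P_0$ and from the inclusion of a small ball around $b$ in $D$.
\end{proposition}

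\begin{proof}
The relations \eqref{zeros} hold throughout the family of Proposition \ref{unique}. So both constructions can be carried out over $[0,1]$, with $L$ and $D$ chosen uniformly by compactness. Shrinking $L$ does not change $\beta$, by excision, and any two retractions are homotopic on a smaller neighbourhood. The pull-back of a chart under a base change is a chart. Finally, both compositions are the class of $\Phi$ on the product of $L$ with a small ball around $b$.
\end{proof}

This proves part (2) of the Theorem. When $W$ is Morse--Bott and $b$ is a critical point, $\V_b\to\V$ is an equivalence. The proposition then says that $\beta$ is a deformation invariant along the critical locus.

\subsection{A criterion for algebraicity}
Let $\cA\subseteq B$ be the image of $Z$. It is a closed analytic subset, because the relative moduli space is proper. The class $v_2$ is algebraic at the points of $\cA$, and by Griffiths transversality
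\[\cA\subseteq\{b:\ v_2\text{ is of type }(2,2)\text{ on }X_b\}\subseteq\{W=dW=0\}.\]
If $0\notin\cA$, the invariants are zero. So the following proposition proves part (3) of the Theorem.

\begin{proposition}\label{support}
Suppose that $\cA$ has codimension $c$ at $0$. Then for all $j<c$ we have $[\M_0]_j=0$, and $\beta$ vanishes on $\pi^s_j(\V)$.
\end{proposition}

\begin{proof}
Let $i\colon\cA\to W^{-1}(0)$ be the inclusion. For small $D$ put
\[\Psi:=(i^!\phi)_0\simeq R\Gamma_{\cA}(D\cap W^{-1}(0),\phi).\]
For every prime $\ell$ the complex $\phi\otimes^L\mathbb F_\ell[\dim B]$ is perverse (\cite{KS} \S10.3). So its image under $i^!$ has no cohomology sheaves in degrees less than $-\dim\cA$. Thus $\Psi\otimes^L\mathbb F_\ell$ lies in degrees $\geq c$ for all $\ell$. As $\Psi$ has finitely generated cohomology, it is quasi-isomorphic to a finite complex of free abelian groups placed in degrees $\geq c$.

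Since $Z\subseteq Y\times\cA$, the class $\Lambda$ comes from $H^r_{K,Z}(p^*i^!\phi\otimes\ori)$. Hence $[\M_0]_j$ factors through $H^{-j}(\Psi^\vee)$, which is zero for $j<c$.

Now consider $\beta$. Let $D'$ range over the open subsets of $D\setminus\cA$ that contain both $D_-$ and $O:=(D\cap W^{-1}(0))\setminus\cA$. They form a cofiltered system. The zero set of $\Phi$ in $L\times D$ is proper over $D$, and by \eqref{zeros} its image is disjoint from $D_-\cup O$. So $\beta$ comes from a class in $\operatorname{colim}\EE^0(D,D')$.

For any abelian group $\Pi$ we have
\[\operatorname{colim}H^*(D',D_-;\Pi)=H^*(O,\phi\otimes^L\Pi),\qquad H^*(D,D_-;\Pi)=H^*(D\cap W^{-1}(0),\phi\otimes^L\Pi).\]
The first equality holds by excision, because the unions of $D_-$ with neighbourhoods of $O$ are cofinal. The exact sequence of the triple $(D,D',D_-)$ now gives
\[\operatorname{colim}H^j(D,D';\Pi)=H^j(\Psi\otimes^L\Pi)=0\qquad\text{for }j<c.\]
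Let $\EE_{<c}$ be the Postnikov truncation of $\EE$. The Atiyah--Hirzebruch spectral sequence filters $\EE^0_{<c}(D,D')$, naturally in $D'$, by subquotients of the groups $H^j(D,D';\pi_j\EE)$ with $0\leq j<c$. Hence $\operatorname{colim}\EE^0_{<c}(D,D')=0$. So the composition $\V\to\EE\to\EE_{<c}$ is null, and $\beta$ vanishes on homotopy groups in degrees less than $c$.
\end{proof}

\begin{corollary}
Let $c$ be the codimension at $0$ of the Hodge locus of $v_2$. Suppose that $[\M_0]_c\neq0$, or that $\beta$ is non-zero on $\pi_c^s(\V)$. Then $v_2$ is algebraic along an irreducible component of the Hodge locus through $0$. If $W$ is Morse--Bott and $\beta\neq0$, then $v_2$ is algebraic on the whole Hodge locus near $0$.
\end{corollary}

\section{Invariants that virtual cycles do not see}\label{four}

We first compute $\beta$ on a smooth component. The \emph{stable Euler class} of a real bundle $H$ on a closed manifold $M$ is the class of the zero section in $\pi_0(M^{H-TM})$.

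\begin{proposition}\label{smooth}
Suppose that $W=w_1^2+\dots+w_\rho^2$ in coordinates on a $\rho$-dimensional base. Let $M$ be a smooth connected component of the moduli space on $X_0$, consisting of stable sheaves, and let $\mathrm{Ob}$ be its obstruction bundle. Then $\mathrm{Ob}\cong(H\otimes\C)\oplus\C^\rho$ for a real bundle $H$, and the component of $\beta$ on $M$ is the stable Euler class of $H$.
\end{proposition}

\begin{proof}
Let $Z_M\subseteq Y$ be the principal $G$-bundle over $M$, and let $\nu$ be its normal bundle. Identify a tubular neighbourhood equivariantly with a neighbourhood of the zero section of $\nu$, and $E$ with a pull-back from $Z_M$. For $0<\epsilon\leq1$ replace $s(t,w)$ by $\epsilon^{-1}s(\epsilon t,\epsilon w)$, and $Q(t,w)$ by $Q(\epsilon t,\epsilon w)$. The identity $Q(s)=W$ is preserved, as $W$ is quadratic. The family extends to $\epsilon=0$, where $s=dt+\kappa(w)$ is linear. Since $d$ is injective on $\nu$, the zero set over $w=0$ is $Z_M$ for every $\epsilon$. So we may compute $\beta$ at $\epsilon=0$.

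The identity $Q(dt+\kappa(w))=W$ says that $d\nu$ is isotropic, that $\kappa$ is an isometric embedding, and that their images are orthogonal. Thus we have an invariant orthogonal decomposition
\[E=(\nu\oplus\nu^*)\oplus\C^\rho\oplus E',\qquad \C^\rho\oplus E'\cong(d\nu)^\perp/d\nu .\]
All the forms $q+a\alpha$, $a\in[0,1]$, are non-degenerate and vanish on $d\nu$. So $(d\nu)^\perp/d\nu\cong\mathrm{Ob}$ by Proposition \ref{bundle}.

Choose the real form summand by summand, and let $H$ be the real form of $E'$. Then $\Im$ maps $\nu$ isomorphically onto the real form of $\nu\oplus\nu^*$. It also induces an equivalence $(D,D_-)\to(\R^\rho,\R^\rho\setminus0)$. Finally $\mu$ is transverse to zero on $Z_M$, and its zero set is a principal $K$-bundle over $M$. Dividing by $K$ and cancelling these suspensions, we are left with the zero section of $H$.
\end{proof}

Now let $X_0$ be a projective hyperk\"ahler four-fold with a Lagrangian fibration $h\colon X_0\to\PP^2$, for example the Hilbert square of an elliptic K3 surface. Let $B$ be its polarized deformation space, with symplectic forms $\sigma_b$, and put $\Omega_b=\sigma_b^2$. The morphism $h$ is flat, and the ideal sheaves $F_t:=h^*I_t$ of its fibres are stable. Their reduced virtual dimension in the sense of \cite{BKP} is $\frac12$, so the reduced virtual cycle is zero. We use the trace-free version of Remark \ref{tracefree}.

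\begin{proposition}\label{fibres}
The sheaves $F_t$ form a smooth component $M\cong\PP^2$ of the moduli space. On this component all $[\M_0]_j$ vanish, while $\beta$ is the non-zero element of a group of order two.
\end{proposition}

\begin{proof}
Let $f:=h^*c_1(\cO(1))$, so that $v_2=-f^2$. The classes $f$ and $\sigma_b$ are isotropic for the Beauville--Bogomolov form $(\,,)$. By the Fujiki relation, $W$ is a non-zero multiple of $(f,\sigma_b)^2$. The function $(f,\sigma_b)$ has non-zero differential on $B$, by the local Torelli theorem, because $f$ is not proportional to the polarization. So $W$ is Morse--Bott of rank one. By base change we may restrict to a transverse curve, on which $W=w^2$.

We have $R^kh_*\cO_{X_0}\cong\Omega^k_{\PP^2}$ \cite{Ma}. The groups $\Ext^i(I_t,I_t\otimes\Omega^k)$ are non-zero only for
\[(i,k)=(0,0),\ (1,0),\ (1,1),\ (1,2),\ (2,2).\]
So the Leray spectral sequence gives $\Ext^1(F_t,F_t)=T_t\PP^2$, and $M\cong\PP^2$ is a smooth component. It also gives $\Ext^2(F_t,F_t)=\Ext^1(I_t,I_t\otimes\Omega^1)$, which is an extension of $\End T_t\PP^2$ by $H^1(\PP^2,\Omega^1)=\C$. Thus $\chi(v,v)=3$, and the trace-free virtual dimension is $0$. Since $\V\simeq S^1$, the only homological invariant lies in $H_1(\PP^2)=0$.

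The bundle $H$ of Proposition \ref{smooth} has rank $3$, and $H\otimes\C$ is stably isomorphic to $\End T\PP^2$. Hence
\[p_1(H)=-c_2(\End T\PP^2)=-3.\]
As $p_1\equiv w_2^2$ modulo $2$, we have $w_2(H)\neq0$. So off a $4$-disc, $H$ is isomorphic to $\cO(1)\oplus\R$, which has $p_1=1$. Regluing along the boundary of the disc by $k\in\pi_3(\mathrm{SO}(3))=\Z$ changes $p_1$ by $\pm4k$. Therefore $H$ is obtained from $\cO(1)\oplus\R$ by a generator. Evaluation on a vector is an isomorphism $\pi_3(\mathrm{SO}(3))\to\pi_3(S^2)$. It follows that $H$ has a section with a single zero, at which it is given by the Hopf map.

The stable Euler class of $H$ is therefore the Hopf element $\eta$ on the bottom cell of $(\PP^2)^{H-T\PP^2}$. This spectrum has one cell in each of the dimensions $-1$, $1$, $3$. The attaching map of the $1$-cell is detected by $\mathrm{Sq}^2$ of the Thom class, that is, by $w_2(H)+w_2(T\PP^2)=0$. So $\pi_0$ of the spectrum is $\Z/2$, generated by $\eta$.
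\end{proof}

This completes the proof of the Theorem. The Hopf map can also be the entire Kuranishi map of an isolated sheaf. Our example lives on a Deligne--Mumford stack with non-trivial generic stabilizer, so we describe its local model directly. It shows that virtual dimension is not a lower bound for actual dimension, in contrast with perfect obstruction theories. We do not know such an example on a manifold.

\begin{proposition}\label{isolated}
There are a finite group $\Gamma_0$, acting on an abelian four-fold $A$ and preserving its volume form, and a simple sheaf on $[A/\Gamma_0]$ of real virtual dimension $1$, whose deformation space is $\operatorname{Spec}\C[a,b]/(a^2,ab,b^2)$. The imaginary part of its Kuranishi map is the Hopf map.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the standard two-dimensional orthogonal representation of $S_3$. Then $\End\Sigma=\C\oplus\C\iota\oplus\Sigma'$, where $\iota$ is a skew matrix with $\iota^2=1$, and $\Sigma'\cong\Sigma$ consists of the symmetric traceless matrices. Let $\mathcal H\subseteq\mathrm{GL}_4(\C)$ be generated by the clock and shift matrices $u_1,u_2$, so that $u_1^4=u_2^4=1$ and $u_1u_2=iu_2u_1$. The group $\Gamma:=S_3\times S_3\times\mathcal H$ acts irreducibly on $\mathcal R:=\Sigma\otimes\Sigma\otimes\C^4$, and $\End\mathcal R$ is multiplicity-free. Put
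\[V^*:=(\Sigma'\otimes1\otimes u_1)\oplus(1\otimes\Sigma'\otimes u_2)\subseteq\End\mathcal R,\qquad J:=\iota\otimes\iota\otimes u_1^2u_2^2.\]
The representation $V$ preserves a $\Z[i]$-lattice, so $\Gamma$ acts on $A:=(\C/\Z[i])^4$. The group $\Gamma$ acts on $J$ through the character $\det V$, which has order two. Let $\Gamma_0$ be its kernel.

We have $J^2=1$, and $J$ commutes with $V^*$. If $\varrho$ is an eigenspace of $J$, then $\mathcal R=\operatorname{Ind}_{\Gamma_0}^\Gamma\varrho$. Our sheaf is the skyscraper $F:=\cO_0\otimes\varrho$, for which
\[\Ext^k(F,F)=\Hom_{\Gamma_0}(\Lambda^kV^*,\End\varrho).\]
By Frobenius reciprocity this is the space of $\Gamma$-maps $\Lambda^kV^*\to\End\mathcal R$ whose image commutes with $J$.

The representation $V^*$ has two distinct irreducible summands, and $\Lambda^2V^*$ has three. The commutator embeds each of the latter three in $\End\mathcal R$, with image commuting with $J$. Since $\End\mathcal R$ is multiplicity-free, $\dim\Ext^1=2$ and $\dim\Ext^2=3$. So the real virtual dimension is $2\cdot2-3=1$.

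A deformation of $F$ is an equivariant action of $\operatorname{Sym}V^*$ on $\varrho$. It is given by scalars $a,b$ on the two summands of $V^*$. The operators commute if and only if $s(a,b):=(a^2,ab,b^2)$ vanishes. Now $\tr(e^4)=0$ for $e\in\Ext^1$, by graded cyclicity. So the Serre form vanishes on the image of $s$, and is a multiple of the discriminant on $\operatorname{Sym}^2\C^2$. For an $\mathrm{SU}(2)$-invariant real form, $\Im s$ restricts to an equivariant map $S^3\to\R^3\setminus0$, and this is the Hopf map.
\end{proof}

\end{document}
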